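\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\hf}{\hat f}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\Ups}{\Upsilon}
\newcommand{\tz}{\tilde z}
\newcommand{\tZ}{\tilde Z}
\newcommand{\SLE}{\mathrm{SLE}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}

\title{Continuity of SLE from area integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
$\SLE_\kappa$ is the Loewner chain driven by Brownian motion of speed
$\kappa$. The Rohde--Schramm theorem says that for $\kappa\ne8$ this chain
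is a.s.\ generated by a continuous path.

We give a short proof. An explicit local martingale of the forward flow is
integrated with respect to area, and one use of the maximal inequality then
bounds the derivative of the inverse map at all times and scales together.
A separate section extends the method to $\kappa=8$, using neither the
uniform spanning tree nor the Gaussian free field.
\end{abstract}

\section{Introduction}

Chordal $\SLE_\kappa$ is a random decreasing family of domains $H_t$ in the
upper half plane $\HH$. It is defined through conformal maps
$g_t:H_t\to\HH$, which solve Loewner's equation with driving function
$\xi(t)=\sqrt\kappa\,B_t$. No path appears in the definition. The main
theorem of Rohde and Schramm~\cite[Theorem~5.1]{RS} supplies one: if
$\kappa\ne8$, then a.s.\ the map $\hf_t(w)=g_t^{-1}(w+\xi(t))$ has a limit
$\gamma(t)$ as $w\to0$ for every $t$, the function $\gamma$ is continuous,
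and $H_t$ is the unbounded component of $\HH\setminus\gamma[0,t]$. We
reprove this statement in full as Theorem~\ref{main}. (The later results
of~\cite{RS}, on the phases, transience and dimension of $\gamma$, are not
revisited.)

The difficulty is to bound $|\hf_t'(iy)|$ for all $t$ simultaneously.
In~\cite{RS}, moments of the derivative are computed for a time changed
reverse flow and turned into tail bounds at fixed times. These are summed
over dyadic times, and the gaps are filled by controlling the oscillation of
$\xi$. The proofs in~\cite{La,JL,FS,BJ} also start from fixed time
estimates, which they obtain in various ways. The simplest proof we know,
and the closest to ours, is that of Yuan~\cite[\S3.1]{Yu}; see
also~\cite{MSY}. It uses the forward flow. For each scale, the Koebe
theorems transfer a large value of $|\hf_t'(iy)|$ to a point of a fine grid,
a probability is estimated for each grid point, and the estimates are summed
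over points and scales. A deterministic criterion quoted from~\cite{JL} then
yields the path.

We keep the forward flow, but discretize nothing. For suitable exponents,
$$
M_t(z)=|g_t(z)-\xi(t)|^\lambda\,\bigl(\Im g_t(z)\bigr)^a\,|g_t'(z)|^b
$$
is a positive local martingale. Its integral over a half disk is therefore a
nonnegative supermartingale, which is a.s.\ bounded in $t$. After the
substitution $z=\hf_t(w)$, this integral is a weighted area integral of a
power of $|\hf_t'|$, and the mean value inequality gives the required bound.
The argument needs no time reversal, time change, grid, Borel--Cantelli
lemma or distortion theorem. The passage from the derivative bound to the
path is proved here as well, by a length--area estimate.

The case $\kappa=8$ was settled in~\cite{LSW} through the scaling limit of
the uniform spanning tree, and again in~\cite{AM} through flow lines of the
Gaussian free field and a limit $\kappa\nearrow8$. A more direct analytic
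proof is asked for in the introduction of~\cite{RS}, and we know of none in
the literature. We obtain one by integrating two further local
supermartingales.

Several ingredients are borrowed. The local martingales $M_t(z)$ are well
known; see~\cite{SW}, where versions with several points also appear, and
compare~\cite[Lemma~6.3]{RS}. The process $N_t$ from which we derive them is
a harmonic conjugate of the martingale that couples SLE to the free
field~\cite{MS}. Integrating an SLE local martingale in space to get a
supermartingale is the starting point of~\cite{AS,LS}, where the path is
known to exist and the aim is to construct a measure on it. The first
contact time in Section~\ref{Sred} comes from the proof
of~\cite[Theorem~4.1]{RS}, and the length--area estimate is Wolff's lemma.
Our contributions are the use of the integrated process to construct the
path, and the argument for $\kappa=8$.

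Section~\ref{Sdef} fixes notation and records the maximal inequality.
Section~\ref{Sder} proves the derivative bound, and Section~\ref{Sred} the
deterministic reduction. They are combined in Section~\ref{Scont}, which
finishes the proof for $\kappa\ne8$. Section~\ref{Seight} treats $\kappa=8$,
and Section~\ref{Sfur} raises two questions.

\section{Definitions and background}\label{Sdef}

\subsection{Chordal SLE}

Let $\xi:[0,\infty)\to\R$ be continuous with $\xi(0)=0$. For $z\in\HH$, let
$g_t(z)$, $0\le t<\tau(z)$, be the maximal solution of
\begin{equation}\label{loewner}
\p_t g_t(z)=\frac2{g_t(z)-\xi(t)},\qquad g_0(z)=z.
\end{equation}
Write
$$
H_t:=\{z\in\HH:\tau(z)>t\},\qquad Z_t(z):=g_t(z)-\xi(t),\qquad
Y_t(z):=\Im Z_t(z).
$$
The argument $z$ is often omitted. {\bf Chordal $\SLE_\kappa$} is the case
$\xi(t)=\sqrt\kappa\,B_t$, where $\kappa\ge0$ and $B$ is standard Brownian
motion.

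We use the following basic facts about the differential
equation~\eqref{loewner}; see~\cite[Chapter~4]{La}. The function $\tau$ is
positive and lower semicontinuous. If $\tau(z)<\infty$, then
$\liminf_{t\nearrow\tau(z)}|Z_t(z)|=0$. The map $Z_t:H_t\to\HH$ is a
conformal bijection, and its inverse $\hf_t(w)$ is jointly continuous in
$(t,w)\in[0,\infty)\times\HH$. Finally,
\begin{equation}\label{odes}
\p_t\log Y_t=-2\,|Z_t|^{-2},\qquad \p_t\log|g_t'|=-2\Re\bigl(Z_t^{-2}\bigr).
\end{equation}
In particular, $Y_t$ is strictly decreasing.

Let $D(z,r)$ denote an open disk, and put $U_R:=\HH\cap D(0,R)$ and
$D_w:=D(w,\frac12\Im w)$. Set $m:=\max_{s\le t}|\xi(s)|$. Up to time $t$, a
solution of~\eqref{loewner} moves with speed at most $2$ whenever its
modulus is at least $m+1$. Following it backwards from $w+\xi(t)$ gives
$|\hf_t(w)|\le|w|+m+1+2t$. Hence for each $T<\infty$ there is an integer $R$
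such that
\begin{equation}\label{bounded}
\hf_t(U_3)\subset U_R\qquad\text{for all }t\le T.
\end{equation}

Integrals over plane sets are taken with respect to area. For $p>0$ the
function $|\hf_t'|^p$ is subharmonic, so
\begin{equation}\label{mean}
\int_{D_w}|\hf_t'(u)|^p\,du\ge\frac\pi4\,(\Im w)^2\,|\hf_t'(w)|^p .
\end{equation}

The letter $C$ stands for a finite constant, which may change from line to
line. It may be random and may depend on $\kappa$ and on the time horizon
$T$, but on nothing else.

\subsection{Local martingales and supermartingales}

The next lemma is our only probabilistic estimate.

\begin{lemma}\label{integrate}
Let $U$ be an open subset of a Euclidean space. For each $z\in U$, let
$M_t(z)$ be a nonnegative continuous local supermartingale on a random
interval $[0,\zeta(z))$, and set $M_t(z):=0$ for $t\ge\zeta(z)$. Suppose
that $M_t(z)$ is a jointly measurable function of $z$ and $(B_s)_{s\le t}$,
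and that $\int_U M_0(z)\,dz<\infty$. Then a.s.
$$
\sup_{t\ge0}\int_U M_t(z)\,dz<\infty.
$$
\end{lemma}

\begin{proof}
Fix $z$, and let $\sigma_n\nearrow\zeta(z)$ be a localizing sequence. The
processes $M_t(z)\,1_{t<\sigma_n}$ are supermartingales and increase to
$M_t(z)$, which is thus a supermartingale. By Tonelli's theorem,
$I_t:=\int_U M_t(z)\,dz$ is a nonnegative supermartingale. The maximal
inequality shows that $I_t$ is a.s.\ bounded over rational $t$. Since each
$M_t(z)$ is right continuous, Fatou's lemma extends the bound to all $t$.
\end{proof}

\section{Derivative bound}\label{Sder}

Let $\xi=\sqrt\kappa\,B$. Since $dZ_t=2Z_t^{-1}dt-d\xi$, It\^o's formula
gives
$$
d\log Z_t=(2-\kappa/2)\,Z_t^{-2}\,dt-Z_t^{-1}\,d\xi .
$$
By~\eqref{odes}, the drift cancels in
$$
N_t(z):=\log|Z_t|+(1-\kappa/4)\log|g_t'|,\qquad t<\tau(z).
$$
Adding the two equations in~\eqref{odes} gives
$\p_t\log(Y_t|g_t'|)=-4\,(\Re Z_t^{-1})^2$. Thus $N$ is a local martingale
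with
\begin{equation}\label{dN}
dN_t=-\Re\bigl(Z_t^{-1}\bigr)\,d\xi,\qquad
\langle N\rangle_t=-\frac\kappa4\,\log\frac{Y_t\,|g_t'|}{Y_0}.
\end{equation}

\begin{theorem}\label{der}
For each $\kappa\ne8$ there is an $\alpha>0$ such that for every $T<\infty$,
a.s.
$$
|\hf_t'(iy)|\le C\,y^{\alpha-1}\qquad\text{for all }t\in[0,T],\ y\in(0,1].
$$
\end{theorem}

\begin{proof}
Given $\lambda\in\R$, put $a:=\kappa\lambda^2/8$ and
$b:=a+\lambda(1-\kappa/4)$. By~\eqref{dN},
$$
M_t(z):=|Z_t|^\lambda\,Y_t^a\,|g_t'|^b
=Y_0^a\,\exp\bigl(\lambda N_t-\tfrac12\lambda^2\langle N\rangle_t\bigr)
$$
is a local martingale on $[0,\tau(z))$. As $\kappa\ne8$, we may fix a small
$\lambda$, with the sign of $\kappa-8$, such that $\lambda>-2$, $b<2$ and
$$
q:=-(\lambda+a+b)=\frac\lambda4\,(\kappa-8-\kappa\lambda)>0 .
$$
Then $M_0(z)=|z|^\lambda(\Im z)^a$ is integrable on every $U_R$. Apply
Lemma~\ref{integrate} for all integers $R$, and then choose $R$ as
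in~\eqref{bounded}. The substitution $z=\hf_t(w)$ shows that a.s., for all
$t\le T$,
$$
\int_{U_3}|w|^\lambda\,(\Im w)^a\,|\hf_t'(w)|^{2-b}\,dw
\le\int_{U_R\cap H_t}M_t(z)\,dz\le C .
$$
On $D_{iy}\subset U_3$, both $|w|$ and $\Im w$ lie between $y/2$ and $3y/2$.
So~\eqref{mean} gives $y^{2+\lambda+a}\,|\hf_t'(iy)|^{2-b}\le C$, which is
the claim with $\alpha=q/(2-b)$.
\end{proof}

\section{Reduction}\label{Sred}

This section is deterministic. For the last assertion of the theorem below
we need the classical Carath\'eodory--Torhorst theorem: \emph{if $E$ is a
nonconstant continuous image of $[0,1]$ in the Riemann sphere, then every
conformal map from a disk onto a component of the complement of $E$ extends
continuously to the closed disk.} See~\cite[Theorem~2.1]{Po}
and~\cite[Chapter~VI, \S2]{Wh}.

\begin{theorem}\label{red}
Let $\xi$ be continuous with $\xi(0)=0$, and suppose that for every
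$T<\infty$
\begin{equation}\label{short}
\lim_{h\searrow0}\;\sup_{t\le T}\int_0^h|\hf_t'(y i)|\,dy=0 .
\end{equation}
Then $\gamma(t):=\lim_{y\searrow0}\hf_t(iy)$ exists and is continuous in
$t$. For every $t$, the domain $H_t$ is the unbounded component of
$\HH\setminus\gamma[0,t]$, and $\hf_t$ has a continuous extension to
$\overline\HH$.
\end{theorem}

\begin{proof}
By~\eqref{short}, the continuous functions $t\mapsto\hf_t(iy)$ converge
locally uniformly as $y\searrow0$. So $\gamma$ exists and is continuous.
Since $\hf_s:\HH\to H_s$ is a homeomorphism, $\gamma(s)\notin H_s$. Hence
the unbounded connected set $H_t$ is disjoint from $\gamma[0,t]$. To see
that it is a whole component of $\HH\setminus\gamma[0,t]$, let $L\subset\HH$
be a compact path which contains a point $z_1\in H_t$ and is not contained
in $H_t$. We must show that $L$ meets $\gamma[0,t]$.

Let $z_0$ minimize $\tau$ on $L$; then $\tau(z_0)\le t$. Given
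$0<\eps<\min\{1,Y_t(z_1)\}$, choose $s<\tau(z_0)$ with $|Z_s(z_0)|<\eps^2$.
We have $L\subset H_s$ and $|Z_s(z_1)|\ge Y_t(z_1)>\eps$. Therefore the
connected set $Z_s(L)$ meets each semicircle $\HH\cap\p D(0,r)$ with
$\eps^2<r<\eps$. The image of this semicircle under $\hf_s$ meets $L$ and
contains $\hf_s(ir)$. Call its length $\ell(r)$. By Cauchy--Schwarz
and~\eqref{bounded} with $T=t$,
$$
\int_{\eps^2}^{\eps}\ell(r)^2\,\frac{dr}r\le\pi\area\hf_s(U_1)\le C,
$$
so $\ell(r)^2\le C/|\log\eps|$ for some such $r$. Consequently,
$$
\dist\bigl(\gamma[0,t],L\bigr)\le|\gamma(s)-\hf_s(ir)|+\ell(r)
\le\int_0^\eps|\hf_s'(iy)|\,dy+C\,|\log\eps|^{-1/2}.
$$
By~\eqref{short}, the right hand side tends to $0$ with $\eps$. Thus the
compact sets $L$ and $\gamma[0,t]$ intersect.

It follows that $H_t$ is a complementary component of
$\R\cup\{\infty\}\cup\gamma[0,t]$. This set is a continuous image of
$[0,1]$, because $\gamma(0)=0$. The Carath\'eodory--Torhorst theorem gives
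the extension of $\hf_t$, which is finite on $\R$ since $\hf_t$ is bounded
on bounded sets.
\end{proof}

\section{Continuity}\label{Scont}

\begin{theorem}[Rohde--Schramm]\label{main}
Let $\kappa\ge0$, $\kappa\ne8$. With probability one, the limit
$$
\gamma(t):=\lim_{w\to0,\ w\in\HH}\hf_t(w)
$$
exists for all $t\ge0$ and defines a continuous path in $\overline\HH$, and
for all $t\ge0$ the unbounded component of $\HH\setminus\gamma[0,t]$ is
$H_t$.
\end{theorem}

\begin{proof}
By Theorem~\ref{der}, a.s.\ \eqref{short} holds for every integer $T$. Apply
Theorem~\ref{red}. The continuous extension of $\hf_t$ turns the vertical
limit into an unrestricted one.
\end{proof}

\section{The case $\kappa=8$}\label{Seight}

Nothing above depends on this section, which goes beyond the theorem
of~\cite{RS}.

\begin{theorem}[Lawler--Schramm--Werner]\label{eight}
The conclusion of Theorem~\ref{main} also holds for $\kappa=8$.
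\end{theorem}

Fix $\kappa=8$ and $T<\infty$. It suffices to verify~\eqref{short} a.s. Put
$$
\Ups_t(z):=Y_t/|g_t'|,\qquad S_t(z):=Y_t/|Z_t|,\qquad
\rho_t(y):=y\,|\hf_t'(iy)| .
$$
Thus $2\Ups_t(z)$ is the conformal radius of $H_t$ at $z$, and
$\Ups_t(\hf_t(w))=|\hf_t'(w)|\Im w$. By~\eqref{odes} and~\eqref{dN},
\begin{equation}\label{crit}
N_t=\log\frac{\Ups_t}{S_t},\qquad
\p_t\log\Ups_t=-\frac{4S_t^2}{|Z_t|^2},\qquad
\p_t\langle N\rangle_t=\frac{8\,(1-S_t^2)}{|Z_t|^2}.
\end{equation}
In particular, $\Ups_t$ decreases from $\Ups_0=Y_0$. Let
$V_t(y):=\hf_t(D_{iy})$. By the Koebe $1/4$ and distortion
theorems~\cite[\S1.3]{Po}, there is an absolute constant $c_0\in(0,1)$ such
that
\begin{equation}\label{koebe}
V_t(y)\supset D\bigl(\hf_t(iy),\,c_0\,\rho_t(y)\bigr),\qquad
\Ups_t\ge c_0\,\rho_t(y)\ \text{ on }V_t(y).
\end{equation}

The integral in~\eqref{short} is $\int_0^h\rho_t(y)\,dy/y$. We first show
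that $\rho_t(y)\to0$ uniformly in $t$. We then bound the $dy/y$ measure of
the set of heights $y$ where $\rho_t(y)\ge\delta$. For this we follow one
well chosen point $z$. By Lemma~\ref{two}, each such height forces a moment
at which $S_s(z)$ is not too small, and Lemma~\ref{occ} shows that there are
few such moments.

\begin{lemma}\label{small}
A.s., $\sup_{t\le T}\rho_t(y)\to0$ as $y\searrow0$.
\end{lemma}

\begin{proof}
Fix $z$. As $N$ is a time changed Brownian motion, $\langle N\rangle$ is
a.s.\ bounded on the event that $N$ is bounded below. Now
$N_t\ge\log\Ups_t$, and $\langle N\rangle_t=2\log(Y_0\Ups_t/Y_t^2)$
by~\eqref{dN}. So a.s., for every $z\in\HH$ with rational coordinates,
\begin{equation}\label{implies}
\inf_{t<\tau(z)}\Ups_t(z)>0\quad\Longrightarrow\quad
\inf_{t<\tau(z)}Y_t(z)>0 .
\end{equation}
Suppose that $t_n\le T$, $y_n\to0$ and $\rho_{t_n}(y_n)\ge\delta>0$.
By~\eqref{bounded}, we may assume that the points $\hf_{t_n}(iy_n)$
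converge. By~\eqref{koebe}, some rational $z$ then lies in $V_{t_n}(y_n)$
for all large $n$. Hence $Y_{t_n}(z)\to0$, which forces $t_n\to\tau(z)$,
while $\Ups_{t_n}(z)\ge c_0\delta$. Since $\Ups$ is decreasing, this
contradicts~\eqref{implies}.
\end{proof}

Below, a tilde marks quantities belonging to a second point $\tz$.

\begin{lemma}\label{two}
A.s.\ the following holds for all $t\le T$, $y,\delta\in(0,1]$ and
$z,\tz\in H_t$. If $\Ups_t\ge\delta$, $\tilde\Ups_t\ge\delta$ and
\begin{equation}\label{position}
|Z_t|\le y/2,\qquad|\tZ_t-iy|\le y/2,
\end{equation}
then $|Z_t|\le C\,\delta^{-16}\sqrt{y\,Y_t}$.
\end{lemma}

\begin{proof}
Write $w^*$ for the complex conjugate of $w$, and set
$$
A_t:=\log\frac{|Z_t-\tZ_t^*|^2}{Y_t\,\tilde Y_t}\ge0 .
$$
From~\eqref{loewner} and~\eqref{odes},
$$
\p_tA_t=-4\Re\frac1{Z_t\tZ_t^*}+\frac2{|Z_t|^2}+\frac2{|\tZ_t|^2}
=2\,\bigl|Z_t^{-1}-\tZ_t^{-1}\bigr|^2 .
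$$
Comparison with~\eqref{dN} gives $d\langle N-\tilde N\rangle\le4\,dA$.
Therefore $\exp\bigl((N_t-\tilde N_t)/4-A_t/8\bigr)$ is a local
supermartingale for $t<\min\{\tau(z),\tau(\tz)\}$. Its initial value is at
most $|z/\tz|^{1/4}$, which is integrable on $U_R\times U_R$. Apply
Lemma~\ref{integrate} and change variables as in Theorem~\ref{der}. We find
that a.s., for all $t\le T$,
$$
\int_{U_3}\int_{U_3}\Bigl|\frac uv\Bigr|^{1/4}
\Bigl(\frac{\Im u\,\Im v}{|u-v^*|^2}\Bigr)^{1/8}
|\hf_t'(u)|^{9/4}\,|\hf_t'(v)|^{7/4}\,du\,dv\le C .
$$
Now take $z,\tz$ as in the statement, and restrict the integral to
$u\in D_{Z_t}$, $v\in D_{\tZ_t}$. There $|u|\ge|Z_t|/2$ and
$\Im u\ge Y_t/2$, while $|v|$, $\Im v$ and $|u-v^*|$ all lie in $[y/4,3y]$.
Two applications of~\eqref{mean} give
$$
\Bigl(\frac{|Z_t|}y\Bigr)^{1/4}\Bigl(\frac{Y_t}y\Bigr)^{1/8}
\cdot\delta^{9/4}\,Y_t^{-1/4}\cdot\delta^{7/4}\,y^{1/4}\le C .
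$$
The fourth power of this inequality is the claim.
\end{proof}

Set $r:=1/64$ and
$$
J_t(z):=\int_0^tS_s^r\,d(-\log Y_s)=\int_0^t\frac{2S_s^r}{|Z_s|^2}\,ds .
$$

\begin{lemma}\label{occ}
A.s.\ the following holds for all $t\le T$, $y\in(0,1]$ and
$\delta\in(0,1/2]$. If $\rho_t(y)\ge\delta$, then some $z\in V_t(y)$
satisfies $J_t(z)\le C\,|\log\delta|$.
\end{lemma}

\begin{proof}
By~\eqref{crit} and It\^o's formula, the drift of $S^r=\Ups^re^{-rN}$ is
$\bigl(4r^2S^r-4r(r+1)S^{r+2}\bigr)|Z|^{-2}$. Hence the drift of
$\Ups^2e^{r^2J}(2-S^r)$ is $\Ups^2e^{r^2J}|Z|^{-2}$ times
$$
(2-S^r)(2r^2S^r-8S^2)-4r^2S^r+4r(r+1)S^{r+2}.
$$
Since $0<S\le1$, the first term is at most $4r^2S^r-8S^2$ and the last is at
most $8S^2$. So the drift is nonpositive. Lemma~\ref{integrate}
and~\eqref{bounded} give
$$
\int_{V_t(y)}\Ups_t(z)^2\,e^{r^2J_t(z)}\,dz\le C .
$$
By~\eqref{koebe}, some $z\in V_t(y)$ must have
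$e^{r^2J_t(z)}\le C\delta^{-4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{eight}]
We work on the event where the three lemmas hold; the rest is deterministic.
For $t\le T$ and $\delta\in(0,1/2]$, let
$E=E(t,\delta):=\{y\in(0,1]:\rho_t(y)\ge\delta\}$. We claim that
\begin{equation}\label{few}
\int_{E(t,\delta)}\frac{dy}y\le C\,\delta^{-1/2}\,|\log\delta| .
\end{equation}

Assume that $E\ne\emptyset$. By Lemma~\ref{small}, $E$ has a least element
$y_0$. Take $z\in V_t(y_0)$ as in Lemma~\ref{occ}. Then $|Z_t|\le2y_0$ and
$\Ups_t\ge c_0\delta$. Put
$$
K:=C\,(c_0\delta)^{-16},\qquad\eta:=(20K)^{-2},
$$
where $C\ge1$ is the constant of Lemma~\ref{two}. Consider any $y\in E$ with
$y\ge2y_0/\eta$. Since
$$
Y_t\le2y_0\le\eta y\le c_0\delta\le\Ups_t\le Y_0,
$$
there is a unique $\sigma\in[0,t]$ with $Y_\sigma=\eta y$. We will show that
\begin{equation}\label{angle}
S_\sigma(z)\ge\eta .
\end{equation}

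Let $\tz:=\hf_t(iy)$. Then~\eqref{position} holds at time $t$. Let $s$ be
the least time in $[\sigma,t]$ such that~\eqref{position} holds throughout
$[s,t]$. By monotonicity, $\Ups$ and $\tilde\Ups$ are at least $c_0\delta$
on $[0,t]$. So Lemma~\ref{two} gives
$$
|Z_u|\le K\sqrt{y\,Y_u}\le K\sqrt\eta\,y=y/20,\qquad u\in[s,t].
$$
On this interval $|\tZ_u|\ge y/2\ge|Z_u|$. The driving function cancels in
$\tZ-Z$, and~\eqref{loewner} and~\eqref{odes} yield
$$
\bigl|\p_u(\tZ_u-Z_u)\bigr|\le\frac4{|Z_u|}
=-\frac{2|Z_u|}{Y_u}\,\p_uY_u\le-4K\sqrt y\;\p_u\sqrt{Y_u}.
$$
The integral of the right hand side over $[s,t]$ is at most
$4K\sqrt{y\,Y_s}\le y/5$. As $\tZ_t=iy$, we obtain
$$
|\tZ_s-iy|\le|Z_s|+|Z_t|+y/5\le3y/10 .
$$
Both inequalities in~\eqref{position} are therefore strict at time $s$, and
continuity forces $s=\sigma$. Thus $|Z_\sigma|\le y/2$, which
proves~\eqref{angle}.

Use the value of $Y$ as the variable of integration in $J_t(z)$.
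By~\eqref{angle}, $S\ge\eta$ whenever $Y/\eta\in E\cap[2y_0/\eta,\infty)$.
So this part of $E$ has $dy/y$ measure at most $\eta^{-r}J_t(z)$. The rest
of $E$ lies in $[y_0,2y_0/\eta]$. Hence
$$
\int_E\frac{dy}y\le\eta^{-r}J_t(z)+\log(2/\eta).
$$
Since $\eta^{-1}=C\delta^{-32}$ and $r=1/64$, this proves~\eqref{few}.

Finally, let $m(h):=\sup\{\rho_t(y):t\le T,\ 0<y\le h\}$. By
Lemma~\ref{small}, $m(h)\to0$ as $h\searrow0$. For small $h$ and all
$t\le T$,
$$
\int_0^h|\hf_t'(iy)|\,dy=\int_0^h\rho_t(y)\,\frac{dy}y
\le\int_0^{m(h)}\!\int_{E(t,\delta)}\frac{dy}y\,d\delta
\le C\int_0^{m(h)}\frac{|\log\delta|}{\sqrt\delta}\,d\delta .
$$
The last integral tends to $0$ with $h$. Thus~\eqref{short} holds a.s.\ for
every integer $T$, and Theorem~\ref{red} completes the proof.
\end{proof}

\section{Further discussion}\label{Sfur}

The $\SLE_8$ path has modulus of continuity $|\log h|^{-1/4+o(1)}$. This was
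proved in~\cite{KMS} by means of Liouville quantum gravity, and part of the
argument was made elementary in~\cite{Yu}. Our Lemma~\ref{small} gives no
rate.

\begin{problem}
Recover this modulus, with both bounds, by the method of
Section~\ref{Seight}.
\end{problem}

Our exceptional null sets depend on $\kappa$, as do those of~\cite{RS}.

\begin{problem}
Can area integrals be used to prove~\eqref{short} for all $\kappa$ at once,
for almost every Brownian path $B$?
\end{problem}

\begin{thebibliography}{MSY}

\bibitem[AS]{AS} T.~Alberts and S.~Sheffield.
The covariant measure of SLE on the boundary. arXiv:0810.0940.

\bibitem[AM]{AM} V.~Ambrosio and J.~Miller.
A continuous proof of the existence of the $\SLE_8$ curve.
arXiv:2203.13805.

\bibitem[BJ]{BJ} N.~Berestycki and H.~Jackson.
The Rohde--Schramm theorem, via the Gaussian free field. arXiv:1703.00682.

\bibitem[FS]{FS} P.~K.~Friz and A.~Shekhar.
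On the existence of SLE trace: finite energy drivers and non-constant
$\kappa$. arXiv:1511.02670.

\bibitem[JL]{JL} F.~Johansson Viklund and G.~F.~Lawler.
Optimal H\"older exponent for the SLE path.
\emph{Duke Math. J.} 159 (2011). arXiv:0904.1180.

\bibitem[KMS]{KMS} K.~Kavvadias, J.~Miller and L.~Schoug.
Regularity of the $\SLE_4$ uniformizing map and the $\SLE_8$ trace.
arXiv:2107.03365.

\bibitem[La]{La} G.~F.~Lawler.
\emph{Conformally Invariant Processes in the Plane}.
Amer. Math. Soc., 2005.

\bibitem[LSW]{LSW} G.~F.~Lawler, O.~Schramm and W.~Werner.
Conformal invariance of planar loop-erased random walks and uniform spanning
trees. \emph{Ann. Probab.} 32 (2004).

\bibitem[LS]{LS} G.~F.~Lawler and S.~Sheffield.
A natural parametrization for the Schramm--Loewner evolution.
\emph{Ann. Probab.} 39 (2011).

\bibitem[MSY]{MSY} V.~Margarint, A.~Shekhar and Y.~Yuan.
On Loewner chains driven by semimartingales and complex Bessel-type SDEs.
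\emph{Ann. Appl. Probab.} 34 (2024).

\bibitem[MS]{MS} J.~Miller and S.~Sheffield.
Imaginary geometry I: interacting SLEs.
\emph{Probab. Theory Related Fields} 164 (2016).

\bibitem[Po]{Po} Ch.~Pommerenke.
\emph{Boundary Behaviour of Conformal Maps}. Springer, 1992.

\bibitem[RS]{RS} S.~Rohde and O.~Schramm.
Basic properties of SLE. \emph{Ann. of Math.} 161 (2005).
arXiv:math/0106036.

\bibitem[SW]{SW} O.~Schramm and D.~B.~Wilson.
SLE coordinate changes. \emph{New York J. Math.} 11 (2005).

\bibitem[Wh]{Wh} G.~T.~Whyburn.
\emph{Analytic Topology}. Amer. Math. Soc., 1942.

\bibitem[Yu]{Yu} Y.~Yuan.
Refined regularity of SLE. arXiv:2109.12992.

\end{thebibliography}
\end{document}
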